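# Similarity of Hilbert space operators is a complete analytic equivalence relation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every analytic equivalence relation is Borel reducible to similarity of bounded operators on a separable Hilbert space. In particular, similarity is not a Borel relation, and some similarity orbits are not Borel sets. This follows from a realization theorem: the groups $\{\lambda\in\mathbb T:\lambda T\text{ is similar to }T\}$ are exactly the analytic subgroups of the circle. The same method answers Kaplansky's first test problem for similarity in the negative: there is a compact operator $A$ that is similar to $A\oplus A\oplus A$ but not to $A\oplus A$.

## 1. Introduction

All Hilbert spaces are complex and separable. We write $A\sim B$ if $ZA=BZ$ for some bounded invertible $Z$, and $A^{(k)}$ for the orthogonal sum of $k$ copies of $A$. We put $\mathbb N=\{1,2,\dots\}$ and $e(t)=e^{2\pi it}$.

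### The complexity of similarity

How hard is it to classify operators up to similarity? The standard way to make this question precise is Borel reducibility. An equivalence relation $E$ on a standard Borel space is *Borel reducible* to another one, $F$, if there is a Borel map $f$ such that $xEy\iff f(x)Ff(y)$. An analytic equivalence relation is *complete* if every analytic equivalence relation is Borel reducible to it. Ferenczi, Louveau and Rosendal [FLR] proved that isomorphism of separable Banach spaces is complete.

The strong operator topology makes $\mathcal B(H)$ a standard Borel space on which multiplication is Borel, so similarity is analytic. The best previous results that we know are the following.

* Unitary equivalence is Borel (Hjorth and Törnquist [HT]; see also Ding and Gao [DG]). Wang [W] recently showed that scalar measure classes cannot serve as Borel complete invariants for it.
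* Unitary equivalence of self-adjoint operators is not classifiable by countable structures (Kechris and Sofronidis [KSo]). Similar self-adjoint operators are unitarily equivalent, so the same holds for similarity.
* The classical similarity criterion for weighted shifts [Sh], combined with Rosendal's complete $K_\sigma$ relation [R], shows that every $K_\sigma$ equivalence relation reduces to similarity.

These lower bounds all come from Borel relations. To our knowledge, it was not known whether similarity is Borel, or even whether each similarity orbit is Borel. We determine its complexity exactly.

**Theorem A.** *Similarity on $\mathcal B(\ell^2)$ is a complete analytic equivalence relation. More precisely, there is a quasinilpotent operator $T$ such that, for every analytic equivalence relation $E$ on a standard Borel space $\mathcal X$, some Borel map $\varphi:\mathcal X\to\mathbb T$ satisfies*
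$$xEy\iff \varphi(x)T\sim\varphi(y)T .$$
*The similarity orbit of $T$ is not Borel, even for the norm topology.*

Thus classifying the scalar multiples of one Hilbert space operator up to similarity can be as hard as classifying all separable Banach spaces up to isomorphism. We deduce Theorem A from a description of all the sets
$$G(T)=\{\lambda\in\mathbb T:\lambda T\sim T\}.$$

**Theorem B.** *A set $G\subseteq\mathbb T$ equals $G(T)$ for some $T\in\mathcal B(\ell^2)$ if and only if $G$ is an analytic subgroup of $\mathbb T$. In that case $T$ can be chosen quasinilpotent.*

### Kaplansky's first test problem

Kaplansky's first test problem [Ka] asks whether two objects must be equivalent when each is equivalent to a direct summand of the other. His second asks whether equivalence of $A\oplus A$ and $B\oplus B$ implies equivalence of $A$ and $B$.

Both answers are positive for unitary equivalence (Kadison and Singer [KSi]) and for quasisimilarity of bitriangular operators (Davidson and Herrero [DH]). Both are negative for abelian groups (see Corner [Cor]) and for Banach spaces (Gowers [G]).

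For similarity, Marcoux, Radjavi, Troscheit and Zhang [MRTZ] studied the second problem. Aouichaoui [A] recently answered it negatively, by constructing compact $K,L$ with $K^{(q)}\sim L^{(q)}$ exactly when $q$ is even. We know of no previous solution of the first problem for similarity.

**Theorem C.** *For every integer $m\ge2$ there is a compact quasinilpotent operator $A$ such that, for all $k,l\in\mathbb N$,*
$$A^{(k)}\sim A^{(l)}\iff k\equiv l\pmod m .$$

Take $m=2$. Then $A^{(2)}$ is an orthogonal summand of $A^{(3)}$, and $A^{(3)}$ is similar to the orthogonal summand $A$ of $A^{(2)}$. Yet $A^{(2)}\not\sim A^{(3)}$. So the first test problem has a negative answer. Since $A^{(4)}\sim A^{(6)}$, the same pair is also a counterexample to the second.

### Method

One step of our construction resembles the idea behind the cancellation theorem of [MRTZ, Lemmas 4.8–4.9 and Theorem 4.10]. There, the identity in the corner of
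$$J_2(A)=\begin{pmatrix}0&I\\A&0\end{pmatrix}$$
forces an intertwiner to have a repeated diagonal entry, and invertibility of the intertwiner then constrains that entry.

We place similar corners in the weights of an operator weighted shift. The repeated entry becomes an invertible operator $X$, and we can force it to have uniformly bounded commutators with any prescribed countable family. For Theorem B, the family makes $X$ a Lipschitz function, and the obstruction is a winding number. For Theorem C, the obstruction is the Fredholm index of a repeated diagonal, as in [MRTZ, Lemma 4.8].

Expressing Lipschitz conditions by commutators is an idea of Connes [Con]. Regularity of intertwiners is also combined with a topological obstruction in [A]. Step 3 of Proposition 4 adapts Sierpiński's argument [Si] that free ultrafilters are not measurable.

## 2. Encoding commutator bounds in one operator

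For $b\in\mathcal B(H)$ define operators on $H\oplus H$ by
$$N(b)=\begin{pmatrix}0&b\\0&0\end{pmatrix},\qquad R(b)=I+N(b).$$
Then $N(b)N(c)=0$, $R(b)R(c)=R(b+c)$ and $N(I)=J_2(0)$.

**Lemma 1.** *Let $F:H\oplus H\to H'\oplus H'$ be bounded and invertible, and suppose that $\sup_{j\in\mathbb N}\|R(jI)FR(-jI)\|<\infty$. Then there are bounded $X,Y:H\to H'$, with $X$ invertible, such that for all $b\in\mathcal B(H)$ and $b'\in\mathcal B(H')$,*
$$R(b')FR(-b)=\begin{pmatrix}X&Y+b'X-Xb\\0&X\end{pmatrix}.\tag{1}$$

*Proof.* Write $J=N(I)$ on either space. The polynomial
$$R(jI)FR(-jI)=F+j(JF-FJ)-j^2JFJ$$
is bounded in $j$, so $JF=FJ$. This says that $F=\begin{pmatrix}X&Y\\0&X\end{pmatrix}$. The inverse of $F$ also intertwines the two operators $J$, so it has the same form, and its diagonal entry is an inverse for $X$. Formula (1) follows by multiplication. ∎

**Proposition 2.** *Let $U\in\mathcal B(H)$, and let $\mathcal F\subseteq\mathcal B(H)$ be countable, not necessarily norm bounded. There is a quasinilpotent operator $T$ on $\bigoplus_{n\ge0}(H\oplus H)$ with the following property. For $\lambda\in\mathbb T$, we have $T\sim\lambda T$ if and only if some invertible $X\in\mathcal B(H)$ satisfies*
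$$XU=\lambda UX\qquad\text{and}\qquad\sup_{b\in\mathcal F}\|bX-Xb\|<\infty.\tag{2}$$

*Proof.* Choose a sequence $(b_n)_{n\ge0}$ whose set of values is $\mathcal F\cup\{0,I,2I,\dots\}$, with $b_n=b_{n+1}=0$ whenever $3\mid n$. Choose scalars $w_n>0$ with
$$w_n\bigl(n+1+\|b_{n+1}-b_n\|\bigr)\to0.$$

We compute in the algebra of all lower triangular matrices indexed by the nonnegative integers, with entries in $\mathcal B(H\oplus H)$. No boundedness is required, since each entry of a product is a finite sum. For $\lambda\in\mathbb T$ define $S$ and $Q_\lambda$ by
$$S_{n+1,n}=w_nI,\qquad (Q_\lambda)_{n,n}=N(b_n),\qquad (Q_\lambda)_{n+1,n}=n\lambda N(U),$$
with all other entries zero. Then $Q_\lambda^2=Q_\lambda SQ_\lambda=0$. Put
$$T_\lambda=(I+Q_\lambda)S(I-Q_\lambda)=S+Q_\lambda S-SQ_\lambda .$$
Its only possibly nonzero entries are
$$(T_\lambda)_{n+1,n}=w_nR(b_{n+1}-b_n),\qquad (T_\lambda)_{n+2,n}=\lambda\bigl((n+1)w_n-nw_{n+1}\bigr)N(U).\tag{3}$$
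These tend to zero in norm, so $T_\lambda$ defines a bounded operator.

Let $K_n$ be the subspace of sequences whose coordinates with index less than $n$ vanish. We have $T_\lambda K_n\subseteq K_{n+1}$ and $\|T_\lambda|_{K_n}\|\to0$, so $T_\lambda$ is quasinilpotent. The matrices $I\pm Q_\lambda$ act as mutually inverse bijections on the finitely supported sequences in each $K_n$. The matrix $S$ maps the finitely supported sequences in $K_n$ onto those in $K_{n+1}$. Hence
$$\overline{\operatorname{ran}T_\lambda^n}=K_n.\tag{4}$$

Set $T=T_1$. By (3), the unitary $\Delta=\operatorname{diag}(\lambda^nI)$ satisfies $\Delta T\Delta^{-1}=\lambda T_\lambda$. So $T\sim\lambda T$ if and only if $T_1\sim T_\lambda$.

Suppose that $X$ is invertible and satisfies (2). The diagonal matrix $\widehat X$ with constant entry $X\oplus X$ commutes with $S$. Therefore
$$Z=(I+Q_\lambda)\widehat X(I-Q_1)=\widehat X+Q_\lambda\widehat X-\widehat XQ_1$$
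satisfies $ZT_1=T_\lambda Z$. Its subdiagonal entries are $nN(\lambda UX-XU)=0$. Thus $Z$ is diagonal, with entries
$$\begin{pmatrix}X&b_nX-Xb_n\\0&X\end{pmatrix}.$$
These entries and their inverses are uniformly bounded, so $T_1\sim T_\lambda$.

Conversely, suppose $ZT_1=T_\lambda Z$ with $Z$ bounded and invertible. By (4), both $Z$ and $Z^{-1}$ are lower triangular. The matrix
$$F=(I-Q_\lambda)Z(I+Q_1)$$
is then invertible in the triangular algebra and commutes with $S$. Comparing the $(n+1,n)$ and $(n+2,n)$ entries of $FS=SF$ gives operators $F_0,F_1$ such that
$$F_{n,n}=F_0,\qquad F_{n+1,n}=w_nF_1\qquad(n\ge0).$$
Moreover, $F_0$ is invertible.

The diagonal entries $Z_{n,n}=R(b_n)F_0R(-b_n)$ are uniformly bounded. Lemma 1, applied to $F_0$, yields an invertible $X$ with $\sup_n\|b_nX-Xb_n\|<\infty$. When $3\mid n$ we have $b_n=b_{n+1}=0$, and so
$$Z_{n+1,n}=w_nF_1+n\lambda N(U)F_0-nF_0N(U)=w_nF_1+nN(\lambda UX-XU).$$
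These entries are uniformly bounded too, which forces $XU=\lambda UX$. ∎

## 3. Realizing an analytic subgroup

Fix an analytic subgroup $G\subseteq\mathbb T$. We construct $U$ and $\mathcal F$ so that (2) has an invertible solution exactly when $\lambda\in G$.

### 3.1. Random colourings of Baire space

Let $\Sigma=\mathbb N^{\mathbb N}$. For $s\in\mathbb N^k$, let $[s]=\{\alpha\in\Sigma:\alpha|k=s\}$ be the corresponding cylinder. The set $\{t\in[0,1]:e(t)\in G\}$ is nonempty and analytic. So there is a continuous map $\theta:\Sigma\to[0,1]$ with
$$G=\{e(\theta(\alpha)):\alpha\in\Sigma\}.$$

For each $n\in\mathbb N$ choose a continuous $f_n:\Sigma\to\{0,1,\dots,n\}$ with
$$\|n\theta-f_n\|_\infty\le2.\tag{5}$$
To obtain it, partition $\Sigma$ into the maximal cylinders on which $n\theta$ has oscillation less than $1$. On each of them, take the integer part of one value of $n\theta$. Let $\mathcal C$ be the Boolean algebra generated by the cylinders and the level sets of all the $f_n$. It is countable and consists of clopen sets.

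Consider the compact group
$$\Omega=\prod_{k\ge1}(\mathbb Z/k\mathbb Z)^{\mathbb N^k}$$
with Haar probability measure. A random $\omega\in\Omega$ gives each word of length $k$ one of $k$ colours, uniformly and independently. Let $\Gamma\subseteq\Omega$ be the countable subgroup generated by the finitely supported elements and the element $\mathbf 1$ whose coordinates all equal $1$. By Kolmogorov's zero–one law, a measurable real function on $\Omega$ that is a.e. invariant under every finitely supported translation is a.e. constant.

For $C\in\mathcal C$, $k\in\mathbb N$ and $c\in\mathbb Z/k\mathbb Z$, define a function on $\Omega\times\Sigma$ by
$$\chi_{C,k,c}(\omega,\alpha)=\begin{cases}1&\text{if }\alpha\in C\text{ and }\omega(\alpha|k)=c,\\0&\text{otherwise.}\end{cases}$$
We regard functions on $\Sigma$ as functions on $\Omega\times\Sigma$. Let $V$ be the rational linear span of $\theta$ and all the $\chi_{C,k,c}$. It is a countable set of bounded continuous functions. It contains $1_C=\chi_{C,1,0}$ for $C\in\mathcal C$, and hence every $f_n$.

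For $\gamma\in\Gamma$ put $v^\gamma(\omega,\alpha)=v(\omega+\gamma,\alpha)$. This defines an action of $\Gamma$ on $V$. Indeed, $\theta$ is fixed, and $\chi_{C,k,c}^{\pm\mathbf 1}=\chi_{C,k,c\mp1}$. If $\gamma$ is supported on one word $s$ of length $k$, then
$$\chi_{C,k,c}^{\gamma}=\chi_{C\setminus[s],k,c}+\chi_{C\cap[s],k,c-\gamma(s)},$$
and $\gamma$ fixes $\chi_{C,k',c}$ for $k'\ne k$.

For $u,v\in V$ set
$$d_{u,v}(\omega)=\sup_{\alpha\in\Sigma}\bigl|e(u(\omega,\alpha))-e(v(\omega,\alpha))\bigr|.$$
This function is lower semicontinuous, hence Borel.

### 3.2. The operators

Give $V$ counting measure and let $H=L^2(\Omega\times V)$. For a function $a$ on $\Omega\times V$, write $a_v(\omega)=a(\omega,v)$.

Call $\lambda\in\mathbb T$ *admissible* if there are an invertible $a\in L^\infty(\Omega\times V)$ and a constant $L$ such that, for all $u,v\in V$, all $\gamma\in\Gamma$ and almost every $\omega$,

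* **(a)** $|a_u(\omega)-a_v(\omega)|\le L\,d_{u,v}(\omega)$;
* **(b)** $a_{v^\gamma}(\omega)=a_v(\omega+\gamma)$;
* **(c)** $a_{v+\theta}(\omega)=\lambda a_v(\omega)$.

**Lemma 3.** *There are a unitary $U$ on $H$ and a countable $\mathcal F\subseteq\mathcal B(H)$ such that (2) has an invertible solution if and only if $\lambda$ is admissible.*

*Proof.* Write $M_a$ for multiplication by $a$. Define unitaries $U$ and $W_\gamma$ by
$$(U\xi)_v=\xi_{v-\theta},\qquad (W_\gamma\xi)_{v^\gamma}(\omega)=\xi_v(\omega+\gamma).$$
For $u,v\in V$ and $n\in\mathbb N$, let $B_{u,v,n}\xi$ have $u$-component $\xi_v/(d_{u,v}+1/n)$ and all other components zero. Fix a countable family $\mathcal E$ generating the Borel sets of $\Omega\times V$. Let $\mathcal F$ consist of the operators
$$nM_{1_E},\qquad nW_\gamma,\qquad B_{u,v,n}\qquad(n\in\mathbb N,\ E\in\mathcal E,\ \gamma\in\Gamma,\ u,v\in V).$$

An operator $X$ has uniformly bounded commutators with the operators of the first two kinds exactly when it commutes with them. Since $L^\infty(\Omega\times V)$ is maximal abelian, this means that $X=M_a$ for some $a$ satisfying (b). For such an $X$,
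$$\|B_{u,v,n}M_a-M_aB_{u,v,n}\|=\left\|\frac{a_u-a_v}{d_{u,v}+1/n}\right\|_{L^\infty(\Omega)}.$$
These norms are all at most $L$ exactly when (a) holds. Finally, $M_aU=\lambda UM_a$ is equivalent to (c), and $M_a$ is invertible exactly when $a$ is invertible in $L^\infty$. ∎

### 3.3. Winding numbers

**Proposition 4.** *A number $\lambda\in\mathbb T$ is admissible if and only if $\lambda\in G$.*

*Proof.* If $\lambda=e(\theta(\alpha))$, then $a_v(\omega)=e(v(\omega,\alpha))$ satisfies (a)–(c) with $L=1$.

Conversely, let $a$ be invertible and satisfy (a)–(c). Replacing $a$ by $a/|a|$ and $L$ by $2L\|a^{-1}\|_\infty$, we may assume $|a|=1$. Choose a Borel representative of $a$. Since $V$ and $\Gamma$ are countable, there is a $\Gamma$-invariant conull Borel set $\Omega_0$ on which all the conditions hold pointwise.

**Step 1: a logarithm of $a$.** Let $\overline V$ be the uniform closure of $V$, a real Banach space. Put $\|v\|_\omega=\sup_\alpha|v(\omega,\alpha)|$. For $\omega\in\Omega_0$, condition (a) gives
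$$|a_u(\omega)-a_v(\omega)|\le2\pi L\|u-v\|_\omega .$$
So $v\mapsto a_v(\omega)$ extends to a continuous map $\overline V\to\mathbb T$ satisfying the same inequality. As $\overline V$ is simply connected, there is a unique continuous $h_\omega:\overline V\to\mathbb R$ with
$$h_\omega(0)=0,\qquad a_v(\omega)=a_0(\omega)\,e(h_\omega(v)).$$
The segment from $u$ to $v$ is mapped to a curve in $\mathbb T$ of length at most $2\pi L\|u-v\|_\omega$. Hence
$$|h_\omega(u)-h_\omega(v)|\le L\|u-v\|_\omega.\tag{6}$$

For $v\in V$ and any integer $q>2L\|v\|_\infty$, inequality (6) shows that
$$h_\omega(v)=\frac1{2\pi}\sum_{j=1}^q\operatorname{Arg}\frac{a_{jv/q}(\omega)}{a_{(j-1)v/q}(\omega)},$$
where $\operatorname{Arg}$ is the principal argument. Thus $\omega\mapsto h_\omega(v)$ is Borel, and (b) gives
$$h_\omega(v^\gamma)=h_{\omega+\gamma}(v)\qquad(v\in V,\ \gamma\in\Gamma).\tag{7}$$

Suppose that $v\in V$ is integer-valued. Then $d_{u+v,u}=0$ for $u\in V$. By (a) and continuity, $a_{u+v}(\omega)=a_u(\omega)$ for all $u\in\overline V$. The continuous function $u\mapsto h_\omega(u+v)-h_\omega(u)$ is therefore integer-valued, and hence constant. This proves
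$$h_\omega(v)\in\mathbb Z,\qquad h_\omega(u+v)=h_\omega(u)+h_\omega(v)\qquad(u\in\overline V,\ v\in V\text{ integer-valued}).\tag{8}$$
The same argument, using (c), gives
$$e(h_\omega(\theta))=\lambda,\qquad h_\omega(u+\theta)=h_\omega(u)+h_\omega(\theta)\qquad(u\in\overline V).\tag{9}$$

**Step 2: a finitely additive measure.** For $C\in\mathcal C$, the function $\omega\mapsto h_\omega(1_C)$ is $\Gamma$-invariant by (7). It is therefore a.e. equal to a constant $\mu(C)$. Shrink $\Omega_0$, keeping it invariant and conull, so that $h_\omega(1_C)=\mu(C)$ for all $C\in\mathcal C$ and $\omega\in\Omega_0$.

By (8), $\mu$ is integer-valued and finitely additive. If $C_1,\dots,C_p\in\mathcal C$ are disjoint, then (6) and (8) give
$$\sum_i|\mu(C_i)|=h_\omega\Bigl(\sum_i\operatorname{sgn}(\mu(C_i))\,1_{C_i}\Bigr)\le L.$$
So we can choose disjoint $C_1,\dots,C_p\in\mathcal C$ with all $n_i:=\mu(C_i)$ nonzero and with $p\ge0$ as large as possible.

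By maximality, $\mu$ vanishes on every member of $\mathcal C$ disjoint from all the $C_i$. Also, no $C_i$ splits into two members of $\mathcal C$ of nonzero measure. Hence
$$\mu=\sum_{i=1}^pn_i\mu_i,\qquad \mu_i(C):=\mu(C\cap C_i)/n_i,$$
and each $\mu_i$ is a finitely additive probability measure on $\mathcal C$ with values in $\{0,1\}$.

**Step 3: each $\mu_i$ is a point mass.** Fix $i$ and an integer $k>|n_i|$. We claim that $\mu_i([s])=1$ for some $s\in\mathbb N^k$. Suppose instead that
$$\mu(C_i\cap[s])=0\qquad\text{for all }s\in\mathbb N^k.\tag{10}$$
For $c\in\mathbb Z/k\mathbb Z$, write $\chi_c=\chi_{C_i,k,c}$ and $\psi_c(\omega)=h_\omega(\chi_c)$. The functions $\psi_c$ are Borel and integer-valued on $\Omega_0$.

Let $\gamma$ be supported on a single word $s$, and fix $\omega\in\Omega_0$. As functions on $\Sigma$,
$$\chi_c^\gamma(\omega,\cdot)=\chi_c(\omega,\cdot)+\varepsilon1_{C_i\cap[s]}$$
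for some $\varepsilon\in\{-1,0,1\}$. We can take $\varepsilon=0$ unless $s$ has length $k$. By (6), $h_\omega(v)$ depends only on $v(\omega,\cdot)$. Therefore (7), (8) and (10) give
$$\psi_c(\omega+\gamma)=h_\omega(\chi_c^\gamma)=h_\omega\bigl(\chi_c+\varepsilon1_{C_i\cap[s]}\bigr)=\psi_c(\omega)+\varepsilon\mu(C_i\cap[s])=\psi_c(\omega).$$

By the zero–one law, each $\psi_c$ is a.e. equal to an integer constant. By (7), $\psi_c(\omega+\mathbf 1)=\psi_{c-1}(\omega)$, so these $k$ constants are equal. On the other hand, $\sum_c\chi_c=1_{C_i}$, so $\sum_c\psi_c=n_i$ by (8). Thus $k$ divides $n_i$, contradicting $0<|n_i|<k$. This proves the claim.

Two disjoint cylinders cannot both have $\mu_i$-measure one. So there is $\alpha_i\in\Sigma$ with $\mu_i([\alpha_i|k])=1$ for all large $k$. Each $C\in\mathcal C$ is clopen, and hence either contains or is disjoint from $[\alpha_i|k]$ when $k$ is large. It follows that $\mu_i(C)=1_C(\alpha_i)$.

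**Step 4: conclusion.** Fix $\omega\in\Omega_0$. By (8) and Step 3,
$$h_\omega(f_n)=\sum_in_if_n(\alpha_i).$$
By (5), (6) and (9), $|nh_\omega(\theta)-h_\omega(f_n)|\le2L$. Dividing by $n$ and letting $n\to\infty$ gives $h_\omega(\theta)=\sum_in_i\theta(\alpha_i)$. Since $G$ is a group,
$$\lambda=e(h_\omega(\theta))=\prod_{i=1}^pe(\theta(\alpha_i))^{n_i}\in G.\qquad∎$$

## 4. Proofs of Theorems A and B

*Proof of Theorem B.* Multiplication by a nonzero scalar preserves similarity, so $G(T)$ is a subgroup of $\mathbb T$. It is analytic, being the preimage of the similarity relation under $\lambda\mapsto(\lambda T,T)$.

Conversely, let $G$ be an analytic subgroup. Apply Proposition 2 to the pair $U,\mathcal F$ of Lemma 3. The resulting quasinilpotent operator acts on a separable infinite-dimensional space, and $G(T)=G$ by Proposition 4. ∎

*Proof of Theorem A.* There is a Cantor set $P\subseteq\mathbb T$ that is a basis of a free abelian subgroup $\langle P\rangle$. This classical fact follows from the Mycielski–Kuratowski theorem [Ke, 19.1], because each nontrivial relation $z_1^{n_1}\cdots z_k^{n_k}=1$ defines a closed nowhere dense subset of $\mathbb T^k$.

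Complete analytic equivalence relations exist [FLR]. By the Borel isomorphism theorem, we may take one, $E_*$, on $P$. Let $G$ be the group generated by
$$\{xy^{-1}:x,y\in P,\ xE_*y\}.$$
It is analytic, since analytic sets are closed under finite products, continuous images and countable unions.

For $x\in P$, consider the homomorphism $\langle P\rangle\to\mathbb Z$ that sends the members of the $E_*$-class of $x$ to $1$ and the rest of $P$ to $0$. It vanishes on $G$. Hence, for $y\in P$, we have $xy^{-1}\in G$ if and only if $xE_*y$.

By Theorem B, choose a quasinilpotent $T$ with $G(T)=G$. For $x,y\in P$,
$$xT\sim yT\iff xy^{-1}\in G\iff xE_*y.$$
Any Borel reduction $\varphi$ of $E$ to $E_*$ now has the required property.

If the similarity orbit of $T$ were Borel for the norm topology, then its preimage $G$ under the norm continuous map $\lambda\mapsto\lambda T$ would be Borel. Every analytic equivalence relation would then be Borel, which is false. ∎

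## 5. Proof of Theorem C

### 5.1. The operator

Fix $m\ge2$ and let
$$H=\mathbb C\oplus\bigoplus_{i\ge1}\mathbb C^m.$$
We call the copies of $\mathbb C^m$ *blocks*. For $1\le p,q\le m$, let $E_{pq}$ act as the $(p,q)$ matrix unit on every block and as $0$ on the first summand.

Let $\Lambda$ be the unbounded diagonal operator equal to $0$ on the first summand and to $\log i$ on block $i$. Put
$$\Lambda_j=\min(\Lambda,j),\qquad D=\exp(-\Lambda).$$
For every $s>0$, the operator $D^s$ is compact and injective, with dense range. It commutes with every member of
$$\mathcal F=\{0\}\cup\{jI,\ \Lambda_j,\ \Lambda_jE_{pq}:\ j\in\mathbb N,\ 1\le p,q\le m\}.$$
On $H\oplus H$ we write $D$ for $D\oplus D$.

Let $(b_n)_{n\ge0}$ be a sequence in $\mathcal F$ that takes each value infinitely often. Put $s_n=1-2^{-n}$, and choose $w_n>0$ with $w_n(1+\|b_{n+1}-b_n\|)\to0$. Define a weighted shift on $\bigoplus_{n\ge0}(H\oplus H)$ by
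$$A(x_0,x_1,\dots)=(0,A_0x_0,A_1x_1,\dots),\qquad A_n=w_nD^{s_{n+1}-s_n}R(b_{n+1}-b_n).$$
The weights are compact and tend to zero in norm. So $A$ is compact and quasinilpotent.

The operator $A^{(k)}$ is obtained by the same construction after replacing $H$, and each operator on it, by its $k$-fold sum. Fix $k\le l$. **From now on, unprimed symbols denote $k$-fold sums and primed symbols denote the corresponding $l$-fold sums.** We must show that $A\sim A'$ if and only if $m\mid l-k$.

We use one computation in both directions. Suppose that bounded operators $Z_n$ and $F_n$ are related by $Z_n=R(b_n')F_nR(-b_n)$. Then
$$Z_{n+1}A_n=A_n'Z_n\iff F_{n+1}D^{s_{n+1}-s_n}=(D')^{s_{n+1}-s_n}F_n.\tag{11}$$

### 5.2. Congruence implies similarity

Let $l=k+rm$. Order the blocks so that
$$H=\mathbb C^k\oplus\bigoplus_{i\ge1}\mathbb C^m,\qquad H'=\mathbb C^l\oplus\bigoplus_{i\ge1}\mathbb C^m,$$
with $\Lambda=\log\lceil i/k\rceil$ and $\Lambda'=\log\lceil i/l\rceil$ on the respective $i$th blocks. Let $H_0$ be the sum of $\mathbb C^k$ and the first $r$ blocks of $H$. It has dimension $l$.

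Let $X:H\to H'$ be a unitary that maps $H_0$ onto $\mathbb C^l$ and maps block $i+r$ identically onto block $i$. The numbers
$$\rho_i=\log\lceil(i+r)/k\rceil-\log\lceil i/l\rceil$$
are bounded. For $0\le s\le1$, define $X_s=(D')^sXD^{-s}$ separately on $H_0$ and on each remaining block. On block $i+r$ it equals $\exp(s\rho_i)X$. So $X_s$ and $X_s^{-1}$ are bounded uniformly in $s$.

We also have
$$\sup\{\|b'X_s-X_sb\|:\ b\in\mathcal F,\ 0\le s\le1\}<\infty.$$
Indeed, the difference vanishes for scalar $b$. For $b=\Lambda_j$ or $b=\Lambda_jE_{pq}$, it maps block $i+r$ into block $i$ with norm at most $|\rho_i|\exp|\rho_i|$. It maps $H_0$ into $\mathbb C^l$ with norm bounded independently of $j$ and $s$, because $\Lambda$ and $\Lambda'$ are bounded on these two spaces.

The operators $F_n=X_{s_n}\oplus X_{s_n}$ satisfy the right side of (11). The corresponding operators
$$Z_n=\begin{pmatrix}X_{s_n}&b_n'X_{s_n}-X_{s_n}b_n\\0&X_{s_n}\end{pmatrix}$$
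and their inverses are uniformly bounded. Thus $\bigoplus_nZ_n$ implements $A\sim A'$.

### 5.3. Similarity implies congruence

Suppose $ZA=A'Z$ with $Z$ bounded and invertible. The weights have dense range, so $\overline{\operatorname{ran}A^n}$ consists of the sequences vanishing in coordinates less than $n$. The same holds for $A'$. Hence $Z$ and $Z^{-1}$ are lower triangular. The diagonal entries $Z_n$ of $Z$ are therefore invertible, and they satisfy the left side of (11).

Put $F_n=R(-b_n')Z_nR(b_n)$. Since $s_0=0$, iterating (11) gives
$$F_nD^{s_n}=(D')^{s_n}F_0 .$$
Fix $b\in\mathcal F$. Along the infinitely many $n$ with $b_n=b$, the sequence $(F_n)$ is bounded, so it has a weak operator cluster point $F$. Since $D^{s_n}\to D$ and $(D')^{s_n}\to D'$ in norm,
$$FD=D'F_0 .$$
As $D$ has dense range, this equation determines $F$. In particular, $F$ does not depend on $b$, and
$$\|R(b')FR(-b)\|\le\|Z\|\qquad\text{for all }b\in\mathcal F.$$

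The same argument for $Z^{-1}$ gives a bounded $\widetilde F$ with $\widetilde FD'=DF_0^{-1}$. Then $\widetilde FFD=D$ and $F\widetilde FD'=D'$, so $F$ is invertible. Lemma 1 now provides an invertible $X:H\to H'$ with
$$\kappa:=\sup_{b\in\mathcal F}\|b'X-Xb\|<\infty.$$

Put $C_{pq}=E_{pq}'X-XE_{pq}$. The identity
$$\Lambda_j'C_{pq}=(\Lambda_j'E_{pq}'X-X\Lambda_jE_{pq})-(\Lambda_j'X-X\Lambda_j)E_{pq}$$
shows that $\|\Lambda_j'C_{pq}\|\le2\kappa$. Let $P_j$ be the spectral projection of $\Lambda'$ for $[0,j)$. It has finite rank, and $(I-P_j)\Lambda_j'=j(I-P_j)$. Hence $\|(I-P_j)C_{pq}\|\le2\kappa/j$ for every $j$, and each $C_{pq}$ is compact.

Decompose
$$H=\mathbb C^k\oplus\bigoplus_{p=1}^mE_{pp}H,\qquad H'=\mathbb C^l\oplus\bigoplus_{p=1}^mE_{pp}'H',$$
and let $Y_p=E_{pp}'X|_{E_{pp}H}:E_{pp}H\to E'_{pp}H'$. Compactness of the $C_{pp}$ shows that $X$ is a compact perturbation of
$$0\oplus Y_1\oplus\dots\oplus Y_m,$$
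where $0$ is the zero map $\mathbb C^k\to\mathbb C^l$. So every $Y_p$ is Fredholm.

Compactness of the $C_{pq}$ also shows that $Y_p$ is a compact perturbation of $E_{p1}'Y_1E_{1p}$. Here $E_{1p}$ and $E'_{p1}$ restrict to unitaries between the relevant summands. Hence all the $Y_p$ have the same index, and
$$0=\operatorname{ind}X=k-l+m\operatorname{ind}Y_1 .$$
Thus $k\equiv l\pmod m$. ∎
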